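# Null-Controllability of a Viscous Fluid in a Cavity by a Force on a Small Part of Its Elastic Wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a two-dimensional viscous incompressible fluid in a polygon, one side of which is a clamped, structurally damped beam. We prove that the linearized system is null-controllable in any time by a scalar force on an arbitrarily small part of the beam, with no control in the fluid. For a rectangular cavity, we deduce the local null-controllability of the nonlinear moving-boundary problem. The proof rests on a stability estimate obtained by continuing solutions analytically around a corner. It also shows that the Stokes system in any polygon is null-controllable by a normal velocity on any boundary segment.

## 1. Introduction and main results

A viscous fluid bounded by an elastic wall is a basic model of fluid-structure interaction. The wall is the part of such a system on which one can most easily act. Whether a force on the wall alone can control the fluid has been studied since the work of Lions and Zuazua [15]. The difficulty is that the wall moves only in the normal direction, so that the dual problem asks us to recover a flow from its boundary pressure.

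Let $\Gamma=(0,\ell)$, let $J\Subset\Gamma$ be a nonempty open interval, and fix $\kappa>0$, $\alpha>0$, $\beta\ge0$. We set
$$\mathcal P\eta=\partial_t^2\eta+\kappa\partial_x^4\eta-\beta\partial_x^2\eta-\alpha\partial_t\partial_x^2\eta .$$
In the model studied by Raymond [19], the fluid occupies $\Omega_\eta=\{0<x<\ell,\ 0<y<1+\eta(t,x)\}$ and
$$
\begin{cases}
\partial_tu+(u\cdot\nabla)u-\Delta u+\nabla p=0,\quad \operatorname{div}u=0&\text{in }\Omega_\eta,\\
u=(\partial_t\eta)e_2\ \text{ on the beam},\quad u=0&\text{on the rest of }\partial\Omega_\eta,\\
\mathcal P\eta=\big[p-(\nabla u+\nabla u^{\top})(e_2-\partial_x\eta\, e_1)\cdot e_2\big]_{y=1+\eta}+\mathbf 1_Jh&\text{on }\Gamma,\\
\eta=\partial_x\eta=0&\text{on }\partial\Gamma .
\end{cases}\tag{1.1}
$$

We study its linearization in a more general geometry. Let $\Omega$ be the interior of a simple polygon, convex or not, with outward normal $n$. Its angles belong to $(0,2\pi)\setminus\{\pi\}$. We identify $\Gamma$ with one of its sides and consider
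$$
\begin{cases}
\partial_tu-\Delta u+\nabla p=0,\quad \operatorname{div}u=0&\text{in }\Omega,\\
u=\mathbf 1_\Gamma(\partial_t\eta)\,n&\text{on }\partial\Omega,\\
\mathcal P\eta=p+\mathbf 1_Jh&\text{on }\Gamma,\\
\eta=\partial_x\eta=0&\text{on }\partial\Gamma .
\end{cases}\tag{1.2}
$$
Incompressibility makes $\int_\Gamma\eta$ constant, so this integral must vanish if the system is to reach rest. We write $H^j_*$ for the functions of $H_0^j(\Gamma)$ with zero mean, where $H^0_0=L^2$. The state $Y=(u,\eta,\partial_t\eta)$ belongs to
$$\mathscr H=\{(u,\eta,v)\in L^2(\Omega)^2\times H^2_*\times H^0_*:\ \operatorname{div}u=0,\ u\cdot n=\mathbf 1_\Gamma v\},$$
and (1.2) is well posed in this space (Section 2).

### 1.1 Control problem

**Definition 1.1.** System (1.2) is *null-controllable at time $T$ with cost $C_T$* if, for every $Y(0)\in\mathscr H$, some control with $\|h\|_{L^2((0,T)\times J)}\le C_T\|Y(0)\|_{\mathscr H}$ gives $Y(T)=0$.

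**Theorem 1.2.** *System (1.2) is null-controllable at every time $T>0$. For each $\varepsilon>0$ there is $C$, independent of $T$, such that one can take*
$$C_T=C\exp(CT^{-1-\varepsilon}).\tag{1.3}$$

**Theorem 1.3.** *For every $T>0$ there is $\delta>0$ with the following property. Let $\eta_0\in H^3(\Gamma)\cap H^2_*$ and $\eta_1\in H^1_*$. Let $u_0\in H^1(\Omega_{\eta_0})^2$ be divergence free, equal to $\eta_1e_2$ on the beam and to $0$ on the rest of the boundary. If*
$$\|u_0\|_{H^1}+\|\eta_0\|_{H^3}+\|\eta_1\|_{H^1}\le\delta,$$
*then there is $h\in L^2((0,T)\times J)$ for which (1.1) has a strong solution starting from $(u_0,\eta_0,\eta_1)$ and satisfying $(u,\eta,\partial_t\eta)(T)=0$.*

Strong solutions are defined in Section 4.2.

**Remark 1.4.** The interval $J$ may be far from the vertices, but the proof needs a vertex. In a periodic channel, the shear flows $e^{-k^2\pi^2t}(\sin k\pi y,0)$ exert no normal force on the beam, and the analogue of Theorem 1.2 is false. We do not know whether $\varepsilon=0$ is allowed in (1.3).

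By duality, Theorem 1.2 is equivalent to an observability inequality. For a solution of (1.2) with $h=0$, set
$$\operatorname{Obs}_T=\|\partial_t\eta\|_{L^2((0,T)\times J)}.$$

**Theorem 1.5.** *Every such solution satisfies $\|Y(T)\|_{\mathscr H}\le C_T\operatorname{Obs}_T$, with $C_T$ as in (1.3).*

### 1.2 Stability estimate for the coupled system

Theorem 1.5 follows from our main estimate.

**Theorem 1.6.** *Let $0<\nu<\mu<1$. There is $T_0>0$ such that, for $0<T\le T_0$, every solution of (1.2) with $h=0$ satisfies*
$$\|Y(T)\|_{\mathscr H}\le \exp(T^{-1-\mu})\operatorname{Obs}_T+\exp(-T^{-1-\nu})\|Y(0)\|_{\mathscr H}.\tag{1.4}$$

To prove it, we continue the solution around each vertex to arbitrarily wide sectors of the Riemann surface of the logarithm. In a wide sector, smallness travels from $J$ to points very close to the vertex with little loss. We then reconstruct the flow near an endpoint of $\Gamma$ from the continued boundary data. The reconstruction is Lipschitz stable, and this lets us absorb the remaining neighborhood of the vertex.

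### 1.3 Further results – normal boundary control of the Stokes system

We call the above setting the *elastic case*. In the *rigid case*, $Y=u$ solves the Stokes system with $u=0$ on all of $\partial\Omega$, we put $\eta=0$, and
$$\operatorname{Obs}_T=\|\partial_xp\|_{H^{-4}((0,T)\times J)}.$$
Here we take initial data in the domain of every power of the Stokes operator. We prove Theorems 1.5 and 1.6 in both cases at once, and obtain the following result.

**Theorem 1.7.** *Let $T>0$, and let $u_0\in L^2(\Omega)^2$ satisfy $\operatorname{div}u_0=0$ and $u_0\cdot n=0$. There is $h\in H^3_0((0,T)\times J)$, with $\int_Jh(t)=0$ and $\|h\|_{H^3}\le C_T\|u_0\|_{L^2}$, such that the solution of*
$$\partial_tu-\Delta u+\nabla p=0,\quad\operatorname{div}u=0,\quad u|_{\partial\Omega}=\mathbf 1_Jh\,n,\quad u(0)=u_0$$
*vanishes at time $T$. The constant $C_T$ is as in (1.3).*

### 1.4 Scientific context

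For a simplified linear model with a force on the structure, Lions and Zuazua [15] proved approximate controllability in generic analytic domains, and showed that it fails in a ball. Osses and Puel obtained approximate controllability when the elastic and rigid walls meet at a right angle [17], and later at any angle other than $\pi$ and $3\pi/2$ [18]. The idea that a corner forces unique continuation from the pressure is theirs. Their argument concerns eigenfunctions and is qualitative. Raymond [19] proved that (1.1) is locally stabilizable, at any exponential rate, by a force on the beam. To our knowledge, null-controllability by such a force was open, even for (1.2) in a rectangle with a control on the whole beam.

Lequeurre [13] proved a null-controllability result with the beam replaced by a finite-dimensional approximation. Buffe and Takahashi treated the damped beam in a periodic channel, first with controls in both media [5], then with a control in the fluid only [6].

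For the Stokes system in a periodic channel, Chowdhury, Mitra and Renardy [7] used a normal velocity on a whole wall to control all modes except the shear flows. Recent preprints [10, 23] obtain global results for the Navier–Stokes equations in fixed domains with normal boundary controls. In [10] the missing components are generated by the convection term, whereas Theorem 1.7 concerns the linear system.

We use Vekua's transform [21] and reflection in the spirit of Lewy [14] and Duffin [8]. Deriving observability from analyticity and a telescoping argument follows [2, 9, 16]. To pass from an observation of $\eta$ to one of $\partial_t\eta$, we differentiate in time and invert the generator, as in [5, Section 5] and [3, Section 4]. The nonlinear iteration is of the type used in [1].

Section 2 sets up the semigroup. Section 3 deduces Theorem 1.6 from two local estimates. Section 4 proves the observability and controllability results, and Section 5 proves the local estimates.

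## 2. Functional setting

We use complex spaces for the linear theory. Real controls are obtained by taking real parts. Write $\nabla^\perp=(-\partial_y,\partial_x)$, and let $L^2_{\rm sol}$ and $H^1_{\rm sol}$ be the closures in $L^2$ and $H^1$ of the divergence-free test fields.

Choose coordinates in which $\Gamma=(0,\ell)\times\{0\}$ and $n=e_2$ on $\Gamma$. Let $\chi\in C_c^\infty([0,1))$ equal $1$ near $0$. For small $c>0$, the region $\{0<-y<cx(\ell-x)\}$ lies in $\Omega$. In this region we set
$$\mathcal Lv=\nabla^\perp\Big[\chi\Big(\frac{-y}{cx(\ell-x)}\Big)\int_0^xv\Big],\tag{2.1}$$
and we extend by zero. Hardy's inequality shows that $\mathcal L:H^j_*\to H^j(\Omega)^2$ is bounded for $j=0,1,2$. The field $\mathcal Lv$ is divergence free and lifts the boundary value $\mathbf 1_\Gamma vn$.

Set $s(\eta,\xi)=\kappa(\eta'',\xi'')+\beta(\eta',\xi')$ and $\|(u,\eta,v)\|_{\mathscr H}^2=\|u\|^2+s(\eta,\eta)+\|v\|^2$. Let
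$$\mathscr W=\{(\varphi,\xi):\xi\in H^2_*,\ \varphi-\mathcal L\xi\in H^1_{\rm sol}\}.$$
We say that $Y=(u,\eta,v)\in\mathcal D(\mathcal A)$, with $\mathcal AY=(f,v,g)\in\mathscr H$, when $(u,v)\in\mathscr W$ and
$$(f,\varphi)+(g,\xi)+(\nabla u,\nabla\varphi)+\alpha(v',\xi')+s(\eta,\xi)=0\qquad\forall(\varphi,\xi)\in\mathscr W.\tag{2.2}$$

De Rham's theorem gives $p$ with $f-\Delta u+\nabla p=0$. Away from the vertices, $(u,p)\in H^2\times H^1$ up to the boundary. Since $\partial_nu\cdot n=0$ on $\Gamma$, Green's formula shows that $g+\kappa\eta''''-\beta\eta''-\alpha v''-p$ is constant on $\Gamma$. We normalize $p$ so that this constant is zero. Then (1.2) reads
$$Y'=\mathcal AY+\Pi(0,0,\mathbf 1_Jh),$$
where $\Pi$ is the orthogonal projection onto $\mathscr H$.

For the rectangle, analyticity of the semigroup is due to Raymond [19]. We need it in every polygon.

**Proposition 2.1.** *The operator $\mathcal A$ has a bounded inverse and generates an analytic semigroup of contractions. Moreover $\mathcal A^*=\mathcal J\mathcal A\mathcal J$, where $\mathcal J(u,\eta,v)=(u,-\eta,v)$.*

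*Proof.* Given $(f,v,g)$, equation (2.2) with $\xi=0$ determines $u-\mathcal Lv$, and the test functions $(\mathcal L\xi,\xi)$ then determine $\eta$. Thus $\mathcal A$ has a bounded inverse. Also
$$-\operatorname{Re}(\mathcal AY,Y)=d:=\|\nabla u\|^2+\alpha\|v'\|^2,\tag{2.3}$$
so $\mathcal A$ generates a contraction semigroup. The operator $\mathcal J\mathcal A$ is symmetric and onto, hence self-adjoint.

Let $(i\tau-\mathcal A)Y=F$ with $\tau$ real and $|\tau|\ge1$. Testing (2.2) with $(u,v)$ and taking real and imaginary parts gives
$$d+|\tau|\,\big|\|u\|^2+\|v\|^2-s(\eta,\eta)\big|\le C\|F\|\|Y\|.\tag{2.4}$$
Split $\eta=\eta^\flat+\eta^\sharp$ according to whether the eigenvalues of the form $s$ on $H^0_*$ are at most $k^4$ or larger. Recall that $[H^0_*,H^2_*]_{1/2}=H^1_*$. The relation $i\tau\eta=v+F_2$, and (2.2) tested with $(\mathcal L\eta^\sharp,\eta^\sharp)$, give respectively
$$\|\eta^\flat\|_{H^2}\le C\frac{k\sqrt d+\|F\|}{|\tau|},\qquad \|\eta^\sharp\|_{H^2}\le C\frac{|\tau|\|Y\|+\|F\|}{k^2}+C\frac{\sqrt d}{k}.$$
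Take $k^2=N|\tau|$ with $N$ large and fixed. With (2.4), these bounds give $|\tau|\|Y\|\le C\|F\|$, which implies analyticity. ∎

The adjoint of the control operator is $(u,\eta,v)\mapsto v|_J$, and it is unchanged by $\mathcal J$. Hence Theorems 1.2 and 1.5 are equivalent [20, Theorem 11.2.1].

Suppose now that $\Omega$ is a rectangle. In a convex polygon, the Stokes problem with an $L^2$ force and zero boundary data has $H^2\times H^1$ regularity [11]. Thus $(u,\eta,v)\mapsto(u-\mathcal Lv,\eta,v)$ gives isomorphisms
$$\mathscr H\simeq L^2_{\rm sol}\times H^2_*\times H^0_*,\qquad \mathcal D(\mathcal A)\simeq (H^2\cap H^1_{\rm sol})\times(H^4\cap H^2_*)\times H^2_*.$$
By interpolation,
$$\mathscr V:=[\mathscr H,\mathcal D(\mathcal A)]_{1/2}\simeq H^1_{\rm sol}\times(H^3\cap H^2_*)\times H^1_*.$$
Maximal regularity for analytic semigroups on Hilbert spaces [4] gives, on the time interval $(0,1)$,
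$$\|Y\|_{H^1(\mathscr H)\cap L^2(\mathcal D(\mathcal A))\cap C(\mathscr V)}\le C\big(\|Y(0)\|_{\mathscr V}+\|Y'-\mathcal AY\|_{L^2(\mathscr H)}\big).\tag{2.5}$$

## 3. Stability estimate for the coupled system

**Notation.** We write $\mathbb D(t,\tau)$ for the complex disc of center $t$ and radius $\tau$. A *solution on a disc* is a holomorphic $\mathcal D(\mathcal A)$-valued solution of $Y'=\mathcal AY$. In the rigid case, $\mathcal A$ is the Stokes operator on $\mathscr H=L^2_{\rm sol}$. We write $u=\nabla^\perp\psi$, with $\psi=0$ on $\partial\Omega\setminus\Gamma$. Constants $C,c$ do not depend on the solution or on $t,\tau,R,T$.

For $O\in\partial\Omega$, let $2R_O$ be the smaller of $1$ and the distance from $O$ to the closed sides not containing $O$. For $R\le R_O$, in counterclockwise polar coordinates at $O$,
$$\Omega\cap B(O,R)=S_R=\{0<r<R,\ 0<\theta<\theta_0\}.$$
We denote by $O_*$ the endpoint of $\Gamma$ at which $\Gamma$ is the side $\theta=0$. Set
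$$E_R(t)=\|\psi(t)\|_{H^2(S_R)}+\|\eta(t)\|_{H^2(\Gamma\cap B(O,R))}.$$
By (2.3), $E_R\le C(\|Y\|+\|Y'\|)$. On the Riemann surface of the logarithm, let
$$\Sigma(R,\Theta)=\{0<|z|<R,\ |\arg z|<\Theta\}.$$

### 3.1 Two local estimates

The following propositions are proved in Section 5.

**Proposition 3.1 (continuation).** *Let $O\in\partial\Omega$. There is $a\in(0,1)$ such that, for every $\Theta>0$, the following holds with a constant $C=C(O,\Theta)$. For $R\le R_O$, $\tau\le1$ and a solution on $\mathbb D(t,\tau)$, put*
$$\mathcal K=C(R\tau)^{-C}e^{CR^2/\tau}\sup_{\mathbb D(t,\tau)}E_R.$$

1. *The function $(r,\theta)\mapsto u(t,r,\theta)$ extends holomorphically to $r\in\Sigma(R/2,\Theta)$ and $\operatorname{dist}(\theta,[0,\theta_0])<1/10$. There $|u|\le\mathcal K$.*
2. *If a side of $S_R$ lies in $\Gamma$, then $\eta$ and the trace of $p$ on that side, as functions of $r$, extend holomorphically to $\Sigma(R/2,\Theta)$. There*
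$$|\partial_z^j\eta|\le\mathcal K\quad(0\le j\le3),\qquad |z\partial_zp|\le\mathcal K|z|^{-a}.$$

*The extensions are also holomorphic in time.*

At $O_*$, fix $b\in(a,1)$ and define from these extensions
$$F=(z\partial_zp,\ \partial_z^2\eta,\ \partial_z^3\eta),\qquad m_R(t)=\sup_{z\in\Sigma(R,6\pi)}|z|^b|F(t,z)|.$$

**Proposition 3.2 (reconstruction).** *There are $C,L>0$ such that, for $R\le R_{O_*}/2$ and any solution on a disc containing $\overline{\mathbb D}(t,LR^2)$,*
$$E_{R/4}(t)+\sup_{S_{R/4}}|u(t)|\le CR^{-C}\sup_{\mathbb D(t,LR^2)}m_R .$$

### 3.2 Propagation of smallness

Fix $\mu\in(0,1)$. A quantity is *moderate* if it is bounded by $Ce^{C/T}$. It is *negligible* if, for every $\nu\in(0,\mu)$, it is bounded by $\exp(-T^{-1-\nu})$ for all small $T$. Both notions are uniform in the solution and in the variables over the stated ranges. A moderate quantity times a negligible one is negligible.

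**Lemma 3.3.** *Let $f$ be holomorphic and depend on $T$.*

1. *If $f$ is moderate on a fixed plane domain and negligible on a fixed segment in it, then $f$ and each of its derivatives are negligible on compact subsets.*
2. *Fix $N$, $R_0$ and $\Theta_1$. Suppose that $f$ is moderate on $\Sigma(R_0,\Theta)$ for every $\Theta$, and negligible on $[\rho/2,\rho]$, where $T^N\le\rho\le R_0/2$. Then $f$ is negligible on $\{T^N\le|z|\le R_0/2,\ |\arg z|\le\Theta_1\}$.*

*Proof.* Part 1 follows from the two-constants theorem and Cauchy's inequality.

For part 2, take $\Theta\ge2\Theta_1$ and $\gamma=\pi/(2\Theta)$. The map $z\mapsto(z/R_0)^\gamma$ sends the sector onto a half-disc. Compare the harmonic measure of the image of $[\rho/2,\rho]$ with the Green function of the half-disc whose pole is the image of $3\rho/4$. At the points under consideration, this harmonic measure is at least
$$c_\Theta\min(|z|/\rho,\rho/|z|)^\gamma\ge c\,T^{N\gamma}.$$
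Hence $\log|f|\le C_\Theta/T-cT^{-1-\nu'+N\gamma}$ for every $\nu'<\mu$ and small $T$. Given $\nu<\mu$, choose $\nu'\in(\nu,\mu)$, and then $\Theta$ with $N\gamma<\nu'-\nu$. ∎

By analyticity of the semigroup, there is $c_0>0$ such that, with $\mathbb D_j=\mathbb D(T/2,jc_0T)$ and $T\le1$,
$$\sup_{\mathbb D_8}\|\partial_t^kY\|\le C_kT^{-k}\|Y(0)\|.\tag{3.1}$$

**Lemma 3.4.** *Let $j\le6$, and let $m\ge0$ be moderate on $\mathbb D_7$. Suppose that*
$$m(t)\le\epsilon_T+\tfrac12\sup_{\mathbb D(t,CT^4)}m\qquad(t\in\mathbb D_j),$$
*with $\epsilon_T$ negligible. Then $m$ is negligible on $\mathbb D_{j-1}$.*

*Proof.* Starting in $\mathbb D_{j-1}$, we can iterate the inequality at least $cT^{-3}$ times. This gives $m\le2\epsilon_T+2^{-cT^{-3}}Ce^{C/T}$. ∎

### 3.3 From the observation to the whole domain – Proof of Theorem 1.6

Normalize $\|Y(0)\|=1$. If $\operatorname{Obs}_T>\exp(-T^{-1-\mu})$, then (1.4) follows from contractivity. We assume the opposite inequality and prove that $Y(T)$ is negligible.

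Let $Z=Y'$ in the elastic case and $Z=Y$ in the rigid case. From now on $u,p,\eta$ refer to the solution $Z$. The observed function is then $f=\eta$ in the elastic case and $f=\partial_xp$ in the rigid case. By (3.1), the constant $\mathcal K$ of Proposition 3.1, with $R=R_O$ and $\tau=c_0T$, is moderate for $t\in\mathbb D_7$ and each fixed $\Theta$.

**Step 1: along $\Gamma$.** Proposition 3.1 at points of $\Gamma$ shows that $f$ is holomorphic and moderate on $\mathbb D_7\times U$, where $U$ is a fixed complex neighborhood of any given compact segment of $\Gamma$.

Let $J'\Subset J$ be an interval. Mollifying at a small scale $\rho$ gives
$$|f(t,x)|\le C\rho e^{C/T}+C\rho^{-5}\operatorname{Obs}_T\qquad(t\in\mathbb D_1\cap\mathbb R,\ x\in J').$$
With $\rho=\exp(-T^{-1-\mu}/6)$, the right side is negligible. Apply Lemma 3.3(1) in $t/T$ and then in $x$. Next apply Lemma 3.3(2) to $z^2f$ at either endpoint $O$ of $\Gamma$. For every $N$, we find that $f$ is negligible when
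$$t\in\mathbb D_6,\qquad T^N\le|z|\le R_O/4,\qquad|\arg z|\le7\pi.$$
We now use Cauchy's inequality and, in the elastic case, $p=\mathcal P\eta$. For every $N$ and for $t\in\mathbb D_5$, this gives two conclusions:

- $F$ is negligible on $\Sigma(R_{O_*}/8,6\pi)\cap\{|z|\ge T^N\}$.
- $\partial_x^2\eta$ is negligible on $\Gamma$ at distance at least $T^N$ from its endpoints.

**Step 2: the vertex $O_*$.** Set $R=T^2$. Apply Proposition 3.1 with radius $R/4$, $\tau=R^2$ and $\Theta=6\pi$, and bound $E_{R/4}$ by Proposition 3.2. For $N\ge3$, small $T$ and $z\in\Sigma(T^N,6\pi)$, we get
$$|z|^b|F(t,z)|\le CT^{N(b-a)-C}\sup_{\mathbb D(t,(L+1)T^4)}m_R,$$
where $C$ does not depend on $N$. Fix $N$ so large that the prefactor tends to $0$ with $T$. Step 1 handles $|z|\ge T^N$. Thus $m_R$ satisfies the hypotheses of Lemma 3.4 with $j=5$, and is negligible on $\mathbb D_4$. By Proposition 3.2, $u$ is negligible on $\mathbb D_3\times S_{T^2/4}$.

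**Step 3: through the fluid.** Let $t\in\mathbb D_3$. Lemma 3.3(2), applied for each $\theta\in[0,\theta_0]$, shows that $u(t)$ is negligible on a fixed open subset of $\Omega$.

Near each interior point, $u(t)$ has a moderate holomorphic extension to a fixed complex neighborhood. Indeed, $\omega=\Delta\psi$ solves the heat equation, so
$$\sum_{j\ge0}\frac{(-1)^js^{2j}}{(2j)!}\partial_t^j\omega(t)$$
is harmonic on $\Omega\times\{|s|<1\}$. It is moderate in $L^2$ by Cauchy's inequality in time. Interior analyticity estimates, first for this function and then for $\Delta\psi=\omega$, give the extension.

Cover $\overline\Omega$ by finitely many such interior neighborhoods and discs $B(O_i,R_{O_i}/4)$ with $O_i\in\partial\Omega$. The vertices are among the $O_i$. Since $\Omega$ is connected, Lemma 3.3(1), used in one variable at a time, carries negligibility to an open subset of each of these sets. In a boundary disc we use the variables $(r,\theta)$, and then Lemma 3.3(2). It follows that, for every $N$, $u(t)$ is negligible on
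$$\overline\Omega\setminus\bigcup_iB(O_i,T^N).$$

**Step 4: conclusion.** In the omitted discs, Proposition 3.1 with $R=T^2$ and $\tau=T^4$ bounds $|u|$ and $|\partial_x^2\eta|$ by $CT^{-C}\sup_{\mathbb D(t,2T^4)}\|Z\|$. Recall that $\partial_t\eta=u\cdot n$ on $\Gamma$. Together with Steps 1 and 3, this yields
$$\|Z(t)\|\le\epsilon_T+CT^{N/2-C}\sup_{\mathbb D(t,2T^4)}\|Z\|\qquad(t\in\mathbb D_3),$$
with $\epsilon_T$ negligible and $C$ independent of $N$. For large $N$, Lemma 3.4 shows that $Z(T/2)$ is negligible. Finally, $\|Y(T)\|\le\|Y(T/2)\|\le C\|Z(T/2)\|$, because $\mathcal A^{-1}$ is bounded. ∎

## 4. Observability and controllability

### 4.1 The linear systems – Proofs of Theorems 1.2, 1.5 and 1.7

Fix an integer $m\ge2$. Set $\mu=1/m$, $\nu=1/(2m)$ and $t_k=\sum_{j\ge k}j^{-m}$. For large $k$ with $t_k\le T$, estimate (1.4) on $(t_{k+1},t_k)$ gives
$$\|Y(t_k)\|\le e^{k^{m+1}}\operatorname{Obs}_T+e^{-k^{m+1/2}}\|Y(t_{k+1})\|.$$
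For large $k$ we also have $k^{m+1/2}\ge(k+1)^{m+1}-k^{m+1}+1$. Hence the bounded sequence $x_k=e^{-k^{m+1}}\|Y(t_k)\|$ satisfies
$$x_k\le\operatorname{Obs}_T+e^{-1}x_{k+1}\qquad(k\ge k_0),$$
for some $k_0\le C(1+T^{-1/(m-1)})$ with $t_{k_0}\le T$. Therefore
$$\|Y(T)\|\le\|Y(t_{k_0})\|\le2e^{k_0^{m+1}}\operatorname{Obs}_T.$$
Choosing $m$ with $(m+1)/(m-1)\le1+\varepsilon$ proves Theorem 1.5 in both cases, and hence Theorem 1.2.

For Theorem 1.7, take $h=\partial_x\xi$ with $\xi\in H^4_0((0,T)\times J)$. The lift $\mathcal Lh$ belongs to $H^1_0(0,T;H^2)$ and vanishes near the vertices. So there is a unique solution with $u-\mathcal Lh\in C(L^2_{\rm sol})\cap L^2(H^1_{\rm sol})$. If $(\varphi,q)$ is a real solution of the rigid case, Green's formula gives
$$(u(T),\varphi(0))=(u_0,\varphi(T))-\int_0^T\!\!\int_J\xi(t,x)\,\partial_xq(T-t,x)\,dx\,dt.$$
By Theorem 1.5, the map $\partial_xq\mapsto(u_0,\varphi(T))$ is a well-defined functional on a subspace of $H^{-4}$, of norm at most $C_T\|u_0\|$. The Hahn–Banach theorem provides $\xi$, with the same norm bound, for which the right side always vanishes. The admissible $\varphi(0)$ are dense, so $u(T)=0$. ∎

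### 4.2 The nonlinear system – Proof of Theorem 1.3

Let $\Omega=(0,\ell)\times(0,1)$ and $X(t,x,y)=(x,y(1+\eta))$. Define $\hat p=p\circ X$, and define $\hat u$ by
$$u\circ X=\Big(\frac{\hat u_1}{1+\eta},\ \hat u_2+\frac{y\,\partial_x\eta}{1+\eta}\hat u_1\Big).$$
This Piola transform preserves the divergence and boundary conditions. By a *strong solution* we mean one with $1+\eta>0$ and
$$\hat u\in H^1(L^2)\cap L^2(H^2),\qquad\hat p\in L^2(H^1),\qquad\eta\in H^2(L^2)\cap L^2(H^4).$$
Let $\|\cdot\|_{\mathbb E}$ be the corresponding norm of $U=(\hat u,\hat p,\eta)$ on the time interval $(0,1)$.

The physical derivatives $\partial_t,\partial_x,\partial_y$ become
$$\partial_t-\frac{y\,\partial_t\eta}{1+\eta}\partial_y,\qquad\partial_x-\frac{y\,\partial_x\eta}{1+\eta}\partial_y,\qquad\frac1{1+\eta}\partial_y.$$
Thus $U$ solves (1.2) with a source $\mathcal N(U)$. Let $c$ denote any smooth function of $(y,\eta,\partial_x\eta,\partial_x^2\eta,\partial_t\eta)$, and let $c^0$ denote one that vanishes when the last four arguments do. The fluid source is a sum of terms of the types
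$$c^0\,(\hat u,\nabla\hat u,\nabla^2\hat u,\partial_t\hat u,\nabla\hat p),\qquad c\,(\partial_t\partial_x\eta,\partial_x^3\eta)\,\hat u,\qquad c\,\hat u\,(\hat u,\nabla\hat u).$$
The beam source has the form $c^0(\hat u,\nabla\hat u)|_\Gamma$, because its linear part $-2\partial_y\hat u_2=2\partial_x\hat u_1$ vanishes on $\Gamma$.

The norm of $\mathbb E$ controls the arguments of $c$ uniformly. It also controls $\partial_t\partial_x\eta$, $\partial_x^3\eta$, $\hat u$ and $\nabla\hat u$ in $L^\infty(L^2)$, and $\hat u$ in $L^2(L^\infty)$. On a small ball we therefore have $\mathcal N(0)=0$ and
$$\|\mathcal N(U)-\mathcal N(\widetilde U)\|_{L^2}\le C(\|U\|_{\mathbb E}+\|\widetilde U\|_{\mathbb E})\|U-\widetilde U\|_{\mathbb E}.$$
Put $\varrho=\|Y_0\|_{\mathscr V}+\|h\|_{L^2}$. When $\varrho$ is small, (2.5) and the contraction principle give a strong solution on $(0,1)$ with
$$\|U\|_{\mathbb E}\le C\varrho,\qquad\|Y-Y_{\rm lin}\|_{C([0,1];\mathscr V)}\le C\varrho^2.\tag{4.1}$$
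Here $Y_{\rm lin}$ solves (1.2) with the same data. The transformed initial state of Theorem 1.3 satisfies $\|Y_0\|_{\mathscr V}\le C\delta$.

We may assume $T\le1$. Divide $(0,T)$ into successive intervals of lengths $\frac T4(\frac34)^k$, $k\ge0$. On the $k$-th interval, apply the linear null control of the current state $Y_k$, extended by zero when using (4.1). By (1.3) with $\varepsilon=1$, there is $C$, depending on $T$, such that
$$\varrho_k\le e^{C(16/9)^k}\|Y_k\|_{\mathscr V},\qquad\|Y_{k+1}\|_{\mathscr V}\le e^{C(16/9)^k}\|Y_k\|_{\mathscr V}^2.$$
Since $16/9<2$, induction gives $\|Y_k\|_{\mathscr V}\le(C'\delta)^{2^k}$. For small $\delta$, every $\varrho_k$ is small enough for (4.1), and $\sum\varrho_k<\infty$. The concatenation is a strong solution with an $L^2$ control, and $Y(T)=0$. ∎

## 5. Local estimates near a boundary point

### 5.1 Some Volterra operators

We consider functions $f(t,z)$ that are holomorphic in $t$, with $z$ on a ray or in a sector and $|z|\le1$. Set
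$$M=\partial_t,\qquad D=z\partial_z,\qquad If(z)=z\int_0^1f(sz)\,ds,\qquad\|f\|_\lambda=\sup_z|z|^{-\lambda}|f|.$$
For $\lambda>-1$,
$$\|I^kf\|_{\lambda+k}\le\frac{\|f\|_\lambda}{(\lambda+1)\cdots(\lambda+k)},\qquad\|M^kf(t)\|_\lambda\le\frac{k!}{\tau^k}\sup_{\mathbb D(t,\tau)}\|f\|_\lambda.\tag{5.1}$$

Let $\mathbb A$ be the commutative algebra of series $\Phi(I,MI^2)$, where $\Phi$ is holomorphic near $0\in\mathbb C^2$. An element with nonzero constant term is invertible in $\mathbb A$. In particular $\sigma=(1-MI^2)^{1/2}$ and $1+\sigma$ are invertible. Vekua's transform and its inverse are
$$V=\sum_{k\ge0}\frac{M^kz^kI^k}{4^kk!},\qquad V^{-1}f=f+\sum_{k\ge1}\frac{(-Mz^2/4)^k}{k!\,(k-1)!}\int_0^1(s-s^2)^{k-1}f(sz)\,ds.$$
Dividing these power series in $M$ term by term, we define
$$K=\frac{V-1}{M},\qquad\widetilde K=\frac{\sigma V-1}{M},\qquad\text{so that}\qquad K-\widetilde K=I^2(1+\sigma)^{-1}V.\tag{5.2}$$

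By (5.1) and $(j+2k)!\ge j!\,k!^2$, all these series converge absolutely. For $B\in\mathbb A\cup\{V,V^{-1}\}$,
$$|Bf(t,z)|\le Ce^{C|z|^2/\tau}|z|^\lambda\sup_{\mathbb D(t,\tau)}\|f\|_\lambda.\tag{5.3}$$
The same holds for $K$ and $\widetilde K$, with $|z|^{\lambda+2}$ in place of $|z|^\lambda$. The operators act along rays and preserve holomorphy in $z$. A term $B_k$ that is homogeneous of degree $k$ satisfies $DB_k=B_k(D+k)$. Hence (5.3) also bounds $D^jBf$ in terms of $f,\dots,D^jf$.

**Lemma 5.1.** *On functions with $\|D^jf\|_\lambda<\infty$ for all $j$, locally uniformly in time and for some $\lambda>-1$, the operators $V$ and $V^{-1}$ are inverse to each other, and*
$$(D^2-Mz^2)V=VD^2,\qquad D^2K-KD^2=z^2V,\qquad KD=D\widetilde K.\tag{5.4}$$
*Moreover $\sigma V1=1$ and $\widetilde K1=0$, as series in $M$.*

*Proof.* It suffices to compare the coefficients of each power of $M$ on a ray. We may restrict to monomials, because polynomials approximate $f$ in the norm $\sum_{j\le2}\|D^j\cdot\|_{\lambda'}$ when $-1<\lambda'<\min(\lambda,0)$.

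Replace $M$ by a number $k^2>0$. Then $Vz^m=m!\,(2/k)^m\mathcal I_m(kz)$, where $\mathcal I_m$ is the modified Bessel function. Neumann's expansion [22, §5.2] reads
$$(x/2)^m=\sum_{j\ge0}(-1)^j\frac{(m+2j)(m+j-1)!}{j!}\mathcal I_{m+2j}(x),$$
where the first coefficient is understood as $m!$. It gives $VV^{-1}=1$. The inverse is two-sided because both series start with the identity.

The first identity of (5.4) is Bessel's equation. The second follows from it on dividing by $M$.

Let $\varrho=k/(s+\sqrt{s^2-k^2})$. The Laplace transform of $\mathcal I_m(kz)$ is $\varrho^m/\sqrt{s^2-k^2}$, and for $m\ge1$ that of $m\mathcal I_m(kz)/z$ is $\varrho^m$ [22, §13.2]. The operator $\sigma$ multiplies transforms by $\sqrt{s^2-k^2}/s$. Hence $\sigma V1=1$ and $VD=D\sigma V$. These give the remaining identities. ∎

### 5.2 Pointwise bounds

Fix $O$, a radius $R\le R_O$, and a solution on a disc $\mathbb D$ of radius at most $1$. Put $d(t)=\operatorname{dist}(t,\partial\mathbb D)$. We say that $f$ is *controlled of order $\lambda$* if, for every $j$, there is $C$ such that
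$$|D^jf(t,z)|\le C(Rd(t))^{-C}e^{CR^2/d(t)}\,|z|^\lambda\sup_{\mathbb D}E_R\qquad(t\in\mathbb D,\ |z|\le3R/4).\tag{5.5}$$
For $\lambda>-1$, estimates (5.1) and (5.3) with $\tau=d(t)/2$ show that $M$, $V^{\pm1}$ and the elements of $\mathbb A$ preserve this property. The operators $K$ and $\widetilde K$ raise the order by two, and $\partial_z$ lowers it by one.

If $O$ is not a vertex, we subtract from $\psi$ its affine Taylor polynomial at $O$, and we add $\partial_tu(t,O)\cdot(\mathbf x-O)$ to $p$. This preserves the Stokes equations. It also preserves the boundary values of $p$ and the condition $\partial_\theta\psi=0$ on the sides, because $u(t,O)$ is normal to the boundary. If neither side of $S_R$ is elastic, we normalize $p$ to have zero mean on $S_{R/2}\setminus S_{R/4}$.

**Lemma 5.2.** *There is $a\in[1/2,1)$, depending only on $\theta_0$, such that, for every $k$, the functions $\partial_\theta^k\psi$ and $\partial_\theta^kp$ are controlled of orders $2-a$ and $-a$, uniformly for $\theta\in[0,\theta_0]$. On an elastic side, $\partial_r^4\eta$ is integrable up to $O$, and $|\partial_r^j\eta|$ is bounded for $j\le3$ by the right side of (5.5) with $\lambda=0$.*

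*Proof.* Write $X\prec X'$ if $X\le CR^{-C}\mathcal E X'$, where $\mathcal E$ is the sum of the quantities $E_R(t)$ for finitely many time derivatives of the solution. Any such estimate also holds for the time derivatives, since they are solutions too. By Cauchy's inequality, it suffices to prove the bounds in this sense.

Suppose first that $O$ is a vertex. If one side is elastic, let $\psi_1$ be the stream function (2.1) of $\mathcal L\partial_t\eta$. Otherwise let $\psi_1=0$. The clamping conditions give $|\nabla^2\psi_1|\prec1$ on $S_R$. The function $\psi_2=\psi-\psi_1$ and its gradient vanish on both sides.

Let $e(\rho)=\int_{S_\rho}|\nabla^2\psi_2|^2$. Test $\Delta^2\psi=\Delta\partial_t\psi$ with $\chi_\rho\psi_2$, where $\chi_\rho$ is a radial cutoff equal to $1$ for $r\le\rho$ and to $0$ for $r\ge2\rho$. Poincaré's inequality on circular arcs gives
$$e(\rho)\le C\big(e(2\rho)-e(\rho)\big)+C\rho\,G\,e(2\rho)^{1/2},$$
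where $G=\|\nabla^2\psi_1\|_{L^\infty(S_R)}+\|\nabla\partial_t\psi\|_{L^2(S_R)}\prec1$. Thus $e(\rho)\le\vartheta e(2\rho)+C\rho^2G^2$ for some $\vartheta<1$. Iterating, we find $a\in[1/2,1)$ with
$$\|\nabla^2\psi\|_{L^2(S_\rho)}\prec\rho^{1-a}.$$

Let $|f|_m$ be the $H^m$ norm of $f(\rho\,\cdot)$ on a fixed annular sector, or on the corresponding boundary segment. We shrink this set slightly at each step. At least one side is rigid and $\eta$ is clamped, so for $m=2$ we have
$$|\psi|_m\prec\rho^{2-a},\qquad|\eta|_m\prec\rho^{3/2}.\tag{5.6}$$

Assume (5.6) for some $m\ge2$. The boundary data are $\partial_n\psi=0$, and $\psi=0$ or $\psi=\pm I\partial_t\eta$, with $|I\partial_t\eta|_{m+1}\prec\rho^{5/2}$. Local regularity for the biharmonic Dirichlet problem at a flat boundary gives $|\psi|_{m+1}\prec\rho^{2-a}$. Since $\nabla p=\nabla^\perp(\Delta\psi-\partial_t\psi)$, we obtain $|p-p_\rho|_{m-1}\prec\rho^{-a}$, where $p_\rho$ is the mean of $p$ on the annular sector.

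The means on overlapping annular sectors differ by $\prec\rho^{-a}$. For $\rho$ comparable to $R$ we have $|p_\rho|\prec1$, either by the normalization or by testing $\mathcal P\eta=p$ against a bump function. Summing a geometric series gives $|p|_{m-1}\prec\rho^{-a}$. The trace theorem and $\mathcal P\eta=p$ then give $|\eta|_{m+2}\prec\rho^{3/2}$.

So (5.6) holds for every $m$, and Sobolev embedding gives the bounds on $\psi$ and $p$. It also gives $|\partial_r^2\eta|\prec r^{-1/2}$. The beam equation now yields $|\partial_r^4\eta|\prec r^{-a}$, and integration bounds the lower derivatives.

If $O$ is not a vertex, the same induction on half-discs of radius comparable to $R$ bounds every derivative of $\psi$, $p$ and $\eta$ by $\prec1$. The modified $\psi$ vanishes to second order at $O$, so the result holds with $a=1/2$. ∎

### 5.3 Reflection across the sides – Proof of Proposition 3.1

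**Holomorphic potentials.** Set $\omega=\Delta\psi$ and $q=\omega-M\psi$. The Stokes equations say that $\nabla p=\nabla^\perp q$. Hence $q\pm ip$ is holomorphic in $re^{\pm i\theta}$, and $\Delta\omega=M\omega$.

Let the operators of Section 5.1 act in $r$ at fixed $\theta$, and put
$$w=V^{-1}\omega,\qquad g=\psi-Kw.$$
Since $r^2\Delta=D^2+\partial_\theta^2$, the first two identities of (5.4) show that $w$ and $g$ are harmonic. Also $q=w-Mg$. Define
$$g_\pm(re^{\pm i\theta})=\frac12\Big(g\mp i\int_0^r\partial_\theta g\,\frac{dr'}{r'}\Big),\qquad w_\pm(re^{\pm i\theta})=\frac12(q\pm ip)+Mg_\pm(re^{\pm i\theta}).$$
These functions satisfy the Cauchy–Riemann equations. The pair $(w_+,g_+)$ is defined for $\arg z\in[0,\theta_0]$, and $(w_-,g_-)$ for $\arg z\in[-\theta_0,0]$. By Lemma 5.2, both pairs are smooth up to the bounding rays and controlled of orders $(-a,2-a)$.

Write $f_\pm^\theta(z)=f_\pm(ze^{\pm i\theta})$. Then
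$$\psi(\cdot,\theta)=g_+^\theta+g_-^\theta+K(w_+^\theta+w_-^\theta).\tag{5.7}$$
The last identity of (5.4) gives
$$\partial_\theta\psi=iD\big[g_+^\theta-g_-^\theta+\widetilde K(w_+^\theta-w_-^\theta)\big].$$
The left side vanishes on both sides of the sector, and the bracket tends to zero at $O$. Therefore, for $\theta\in\{0,\theta_0\}$,
$$g_+^\theta-g_-^\theta+\widetilde K(w_+^\theta-w_-^\theta)=0.\tag{5.8}$$
Since $1+M\widetilde K=\sigma V$, the definition of $w_\pm$ gives, on the same sides,
$$p(\cdot,\theta)=-i\sigma V(w_+^\theta-w_-^\theta).\tag{5.9}$$

**One reflection.** Fix a side and omit the superscript $\theta$. Adding and subtracting (5.7) and (5.8), and using (5.2), we get
$$I^2(1+\sigma)^{-1}Vw_\mp=\psi-2g_\pm-(K+\widetilde K)w_\pm.\tag{5.10}$$
On the side, $\partial_r^2\psi=\epsilon M\partial_r\eta$, where $\epsilon=0$ if the side is rigid and $\epsilon\in\{-1,1\}$ if it is elastic. On an elastic side, applying $I^3$ to $\mathcal P\eta=p$ gives
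$$\partial_r\eta=Q^{-1}(I^3p+\wp),\qquad Q=\kappa-(\beta+\alpha M)I^2+M^2I^4\in\mathbb A.\tag{5.11}$$
Here $\wp$ is a polynomial in $r$ of degree at most three. Its coefficients are linear combinations of $M^i\partial_r^j\eta(t,0)$ with $i\le2$ and $j\le3$, and Lemma 5.2 bounds them.

Set $\Lambda=MI^3Q^{-1}\sigma\in\mathbb A$. Differentiate (5.10) twice and insert (5.9) and (5.11). Together with (5.8), this yields
$$
\begin{aligned}
\big[(1+\sigma)^{-1}\mp i\epsilon\Lambda\big]Vw_\mp&=\mp i\epsilon\Lambda Vw_\pm+\epsilon MQ^{-1}\wp-\partial_z^2\big[2g_\pm+(K+\widetilde K)w_\pm\big],\\
g_\mp&=g_\pm+\widetilde K(w_\pm-w_\mp).
\end{aligned}\tag{5.12}
$$
The bracket on the left has constant term $1/2$, so it is invertible in $\mathbb A$.

Suppose that one of the pairs $(w^\theta_\pm,g^\theta_\pm)$ is holomorphic and controlled of orders $(-a,2-a)$ on a sector adjacent to, or containing, the positive axis. Then (5.12) defines the other pair on the same sector, with the same orders. It agrees with the existing pair on the positive axis. By Morera's theorem and the identity theorem, it is a holomorphic continuation of that pair.

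**Iteration.** Suppose that $(w_+,g_+)$ is known for $\arg z\in[A,B]\supset[0,\theta_0]$. The side $\theta=0$ continues $(w_-,g_-)$ to $[A,B]$, and the side $\theta=\theta_0$ continues it to $[A-2\theta_0,B-2\theta_0]$. With its original range, these cover $[A-2\theta_0,B]$. The symmetric statement holds with the signs exchanged. After finitely many steps, both pairs are controlled on any prescribed sector.

Formula (5.7) now makes sense for complex $r$ and $\theta$, and differentiating it gives part 1. At a point that is not a vertex we add back $u(t,O)$, which was bounded in the proof of Lemma 5.2.

Formula (5.9) shows that the trace of $p$ is controlled of order $-a$. In (5.11), the term $I^3Q^{-1}p$ is controlled of order $3-a$. The term $Q^{-1}\wp$ is entire in $z$, and its derivatives are bounded by (5.3) and Cauchy's inequality. This proves part 2. ∎

### 5.4 Reconstruction at a vertex – Proof of Proposition 3.2

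We work at $O_*$, where $\sin\theta_0\ne0$, with the potentials constructed for the radius $R_{O_*}$. By analytic continuation, (5.7)–(5.9) hold for complex $r$.

Put $\overline m=\sup_{\mathbb D(t,LR^2)}m_R$. We write $f=\mathcal O_\lambda$ if $\|f\|_\lambda\le CR^{-C}\overline m$. Each use of $M$ or of (5.3) is made with $\tau=R^2$, and so shrinks the time disc by $R^2$. There are finitely many such uses, and we choose $L$ at the end.

**Step 1: the observed side.** Since $\sigma V1=1$ and $\widetilde K1=0$, replacing $(p,w_\pm)$ by $(p-c(t),w_\pm\mp ic(t)/2)$ preserves (5.7)–(5.9). Choose $c$ so that the trace of $p$ on $\Gamma$ vanishes at $r=R/2$. Integrating $z\partial_zp$ along an arc and then along a ray gives $p=\mathcal O_{-b}$ on $\Sigma(R,6\pi)$. The clamping conditions give $\psi(\cdot,0)=\pm MI^3\partial_z^2\eta=\mathcal O_{2-b}$.

From (5.9), (5.8) and (5.7) at $\theta=0$, we obtain
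$$w_-=w_++\mathcal O_{-b},\qquad g_\pm=-Kw_++\mathcal O_{2-b}\qquad\text{on }\Sigma(R,6\pi).\tag{5.13}$$

**Step 2: the other side.** On $\Sigma(R,4\pi)$, set $v_\pm(z)=w_+(ze^{\pm i\theta_0})$. Then $(Kw_+)(ze^{\pm i\theta_0})=K_\pm v_\pm(z)$, where
$$K_\pm=\sum_{k\ge1}e^{\pm2ik\theta_0}\frac{M^{k-1}z^kI^k}{4^kk!}.$$
Insert (5.13) into (5.7) and (5.8) at $\theta=\theta_0$, where $\psi=0$:
$$
\begin{aligned}
(K-K_+)v_++(K-K_-)v_-&=\mathcal O_{2-b},\\
(\widetilde K-K_+)v_+-(\widetilde K-K_-)v_-&=\mathcal O_{2-b}.
\end{aligned}
$$
Let $y_\pm=Iv_\pm$, $\zeta=e^{2i\theta_0}$ and $H=z^{-1}I$. At order zero in $M$, we have $K=zI/4$ and $\widetilde K=zI/4-I^2/2$. Multiply by $4/z$ and move all terms containing $M$ to the right. The system becomes
$$
\begin{aligned}
(1-\zeta)y_++(1-\bar\zeta)y_-&=f_1,\\
(1-\zeta)y_+-(1-\bar\zeta)y_--2H(y_+-y_-)&=f_2.
\end{aligned}\tag{5.14}
$$

Put $X=(1-\zeta)y_+-(1-\bar\zeta)y_-$. Since $(1-\zeta)^{-1}=\frac12(1+i\cot\theta_0)$, system (5.14) is equivalent to
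$$y_+=\frac{f_1+X}{2(1-\zeta)},\qquad y_-=\frac{f_1-X}{2(1-\bar\zeta)},\qquad(1-H)X=f_2+i\cot\theta_0\,Hf_1.$$
On functions with $\|f\|_\lambda<\infty$, $\lambda>0$, we have
$$(1-H)^{-1}f=f+\int_0^1f(sz)\,\frac{ds}s.$$
So the left side of (5.14) is invertible for $\|\cdot\|_\lambda$, uniformly in $\lambda\ge1-b$. The norm $\|y_\pm\|_{1-b}$ is finite and bounded on the closed time disc, by Section 5.3.

**Step 3: the terms containing $M$.** The functions $f_1,f_2$ are $\mathcal O_{1-b}$ plus series in $M$ applied to $y=(y_+,y_-)$. By (5.2), the coefficient of $M^k$, $k\ge1$, is a linear combination of
$$z^kI^k,\qquad z^{-1}I^{2k+1},\qquad z^{-1}I^{2(k-j)+2}z^jI^{j-1}\quad(1\le j\le k),$$
with coefficients bounded by $C^k$. Each of these operators has degree $2k$ and contains at least $k$ integrations. Inverting (5.14) therefore gives
$$y=y^0+\mathcal By,\qquad y^0=\mathcal O_{1-b},\qquad\mathcal B=\sum_{k\ge1}M^kB_k,$$
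where the $B_k$ do not depend on time and
$$\|B_kf\|_{\lambda+2k}\le\frac{C_1^k\|f\|_\lambda}{(\lambda+1)\cdots(\lambda+k)}\qquad(\lambda\ge1-b).$$

A product $B_{k_1}\cdots B_{k_j}$ with $k_1+\dots+k_j=k$ thus has norm at most $C_1^k/k!$ from the weight $1-b$ to the weight $1-b+2k$. There are at most $2^k$ such products. By (5.1), the terms of order $M^k$ in the Neumann series $\sum_j\mathcal B^jy^0$ contribute at most
$$(2C_1R^2/\tau)^k\sup\|y^0\|_{1-b},$$
at the price of shrinking the time disc by $\tau$.

Take $\tau=4C_1R^2$. The series converges, and the same bound applied to $y$ shows that $\mathcal B^jy\to0$. Hence $y_\pm=\mathcal O_{1-b}$ on $\Sigma(R,4\pi)$.

**Step 4: conclusion.** Since $v_\pm=\partial_zy_\pm$, Cauchy's inequality gives $w_+=\mathcal O_{-b}$ on $\Sigma(3R/4,3\pi)$. By (5.13), $w_-=\mathcal O_{-b}$ and $g_\pm=\mathcal O_{2-b}$ there. Formula (5.7) and Cauchy's inequality in $(r,\theta)$ give
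$$|\nabla^j\psi|\le CR^{-C}\,\overline m\,r^{2-b-j}\qquad\text{on }S_{R/4},\quad j=0,1,2.$$
As $b<1$, this bounds $\sup|u|$ and $\|\psi\|_{H^2}$. Integrating $|\partial_r^3\eta|\le\overline m\,r^{-b}$ from $R/2$ bounds $\partial_r^2\eta$, and hence $\|\eta\|_{H^2}$ by the clamping conditions.

In total, the time disc has shrunk by a fixed multiple of $R^2$. Any larger constant $L$ completes the proof. ∎
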